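\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\begin{document}

\title[The Kupka--Smale theorem for the Navier--Stokes equations]{The Kupka--Smale theorem and Takens' hypotheses for the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Navier--Stokes equations in a bounded domain or a torus of dimension two or three, driven by a time-independent force. We show that for a generic force all steady states and periodic orbits are hyperbolic and all connections between them are transverse. Moreover, as the viscosity varies, they lose hyperbolicity only through nondegenerate fold, Hopf, period-doubling and Neimark--Sacker bifurcations. In particular, the hypotheses on periodic points in Takens' embedding theorem and in its version for continuous observables hold at any prescribed sampling time. Only the force is perturbed, and the exceptional forces form a set which is both meagre and shy.
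\end{abstract}

\maketitle

\section{Introduction}

Suppose that a fluid is stirred steadily and that one quantity is recorded every $\tau$ units of time. Takens \cite{T81} proposed to reconstruct the motion from such a record. He justified the proposal for a generic observable of a \emph{generic} smooth dynamical system. In the later versions of his theorem \cite{SYC91,Rob05,Gut15} the system is fixed, and its genericity is replaced by a hypothesis on periodic points. The topological version reads as follows.

\begin{thm*}[Gutman {\cite[Theorem 1.1]{Gut15}}]
Let $T$ be an injective continuous self-map of a compact metric space $X$ of covering dimension $D<\infty$. Suppose that for $1\le n\le 2D$ the points of period at most $n$ form a set of dimension less than $n/2$. Then for $h$ in a comeagre subset of $C(X,[0,1])$ the map $x\mapsto (h(T^jx))_{j=0}^{2D}$ is an embedding.
\end{thm*}

The assumption that a fluid behaves like a generic system goes back to the theory of turbulence of Ruelle and Takens \cite{RT71}. For vector fields on a manifold, two of its basic consequences are the Kupka--Smale theorem \cite{Kup63,Sma63} and the short list of local bifurcations that occur in generic one-parameter families \cite{Kuz04}. An experimentalist, however, cannot perturb the vector field at will. The equations are
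\begin{equation}\label{NS}
\partial_tu-\nu\Delta u+u\cdot\nabla u+\nabla \pi=f(x),\qquad \dv u=0,
\end{equation}
and the quantity at one's disposal is the force $f$. The question is whether this is enough to make the dynamics generic.

Foias and Temam showed that for a generic force the steady states are nondegenerate and finite in number \cite{FT77}, and that they lie on smooth curves when $\nu$ varies \cite{FT78}. Lower bounds on periods then allow one to apply embedding theorems when $\tau$ is small; see \cite{Rob05,KKZ21} and \cite[Remark 1.2]{Gut15}. Theorems of Kupka--Smale type for partial differential equations, such as \cite{BP97,JR10,BJR22}, concern scalar equations and perturb the \emph{nonlinearity}. We know of no earlier result on generic hyperbolicity of periodic orbits, or on generic transversality, for \eqref{NS}.

The difficulty is the following. A degeneracy of an orbit $u(t)$ is detected by a solution $\Phi(t)$ of the adjoint variational equation. To remove it one needs a perturbation $F$ of the vector field with $\int\langle\Phi(t),F(u(t))\rangle\,dt\neq0$. A steady force sees only $\int\Phi(t)\,dt$, and nothing obvious prevents this integral from vanishing.

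Throughout, $d\in\{2,3\}$ and $\Omega$ is either a bounded connected domain in $\R^d$ with $C^\infty$ boundary and the no-slip condition, or a flat $d$-torus with velocities of mean zero. We call a subset of $L^2=L^2(\Omega;\R^d)$ \textbf{thin} if it is covered by countably many zero sets of real analytic functions, each defined on a ball and not identically zero. We say that a property holds for a \textbf{generic} force if it holds outside a thin set. Such a property is comeagre, and also prevalent in the sense of \cite{SYC91}, in $L^2$, in every $H^s$ with $s\ge0$, and in $C^\infty$. The dynamical terms below are recalled in Section 2. We prove:

\begin{thm}\label{KS}
Fix $\nu>0$ and $\tau>0$. For a generic force $f$, equation \eqref{NS} has the following properties.
\begin{enumerate}
\item Every steady state and every periodic orbit is hyperbolic, and all its multipliers are algebraically simple.
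\item Every homoclinic or heteroclinic connection between them is transverse.
\item Every periodic point of the time-$\tau$ map is a steady state.
\end{enumerate}
\end{thm}

\begin{thm}\label{bif}
For a generic force $f$ the following holds for \emph{all} $\nu>0$. At every non-hyperbolic steady state, the family \eqref{NS} with parameter $\nu$ has a nondegenerate fold or Hopf bifurcation. At every non-hyperbolic periodic orbit it has a nondegenerate fold, period-doubling or Neimark--Sacker bifurcation.
\end{thm}

Takens' proof uses two properties of the map: it has finitely many points of low period, and the eigenvalues at these points are distinct. By Theorem \ref{KS} both hold on every compact invariant set. The theorem quoted above gives:

\begin{cor}\label{takens}
Fix $\nu,\tau>0$. For a generic force and every compact invariant set $X$ of strong solutions of \eqref{NS}, the map
\[
u(0)\mapsto\big(h(u(j\tau))\big)_{j=0}^{2\dim X}
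\]
is an embedding of $X$ for all $h$ in a comeagre subset of $C(X,[0,1])$. When $d=2$ this applies to the global attractor.
\end{cor}

We do not show that $\int\Phi\,dt\ne0$ for a given force. We show that if this integral vanishes for an \emph{open set} of forces, then so does $\int c(u(t))\Phi(t)\,dt$, for every polynomial $c$ in finitely many point values of the velocity. Thus, in a Sard--Smale argument \cite{Sma65}, steady forces are as effective as arbitrary perturbations of the vector field.

To prove this we differentiate the identity repeatedly along rapidly oscillating forces. The Reynolds stress of the resulting waves depends on the ambient flow, and so acts as a feedback. This mechanism is familiar from the anisotropic kinetic alpha effect \cite{FSS87}. The use of nonlinear interactions to enlarge a class of perturbations is also central in control theory \cite{AS05} and in inverse problems \cite{KLU18}. No result from these three papers is used.

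\begin{rem}
For $d=3$ global regularity is not assumed. The theorems concern all steady, periodic and connecting strong solutions, of any size. Theorem \ref{bif} makes no assertion about global bifurcations.
\end{rem}

\section{Preliminaries}

\subsection{The semiflow}
Let $H\subset L^2$ and $V\subset H^1$ be the usual spaces of divergence-free fields. Evolution equations are understood after orthogonal projection to $H$, unless a pressure is displayed. Replacing $u(t)$ by $\nu u(\nu t)$ turns \eqref{NS} into
\begin{equation}\label{NSr}
\partial_tu-\Delta u+\dv(u\otimes u)=rf,\qquad r=\nu^{-2}.
\end{equation}
We rescale $\tau$ accordingly. Let $S^t$ be the local semiflow of \eqref{NSr} on $V$. We use three standard facts.

\smallskip
(A) The map $(t,r,f,u_0)\mapsto S^tu_0$ is real analytic on its open domain in $\{t>0\}$, for $f\in L^2$, and $DS^t$ is compact \cite[Chapter 3]{Hen81}. In particular, two solutions on $\R$ that agree at one time agree at all times.

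\smallskip
(B) If $f$ is smooth, a solution on $\R$ which is bounded in $V$ is smooth on $\R\times\overline\Omega$, with all derivatives bounded \cite{Hey80}. The linearization along it, and its adjoint, have the corresponding smoothing property. Namely, each $C^m$ norm of a solution on $[t,t+1]$ is bounded in terms of its $L^2$ norm and finitely many derivatives of the source on $[t-1,t+2]$.

\smallskip
(C) Call $f$ \emph{polynomial} if its components are polynomials (trigonometric polynomials on the torus). Such forces are dense in $C^\infty$. For polynomial $f$ the map $(x,u_0)\mapsto(S^1u_0)(x)$ is real analytic for $x\in\Omega$.

\smallskip
We recall how (C) follows from the parameter trick of \cite{Ang90,EPS03}. Let $\chi\in C_c^\infty(\Omega)$ equal $1$ on a ball $B$. For small $y\in\R^d$, pull the solution back under $x\mapsto x+t\chi(x)y$ by the Piola transform, which preserves $V$. Multiply the equation by the transposed Jacobian matrix, so that the pressure term remains a gradient. The new equation has the same initial value, and its coefficients and force are analytic in $y$. At $y=0$ its linearization, together with the initial trace, is an isomorphism
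\[
H^1(0,1;H)\cap L^2(0,1;V\cap H^2)\longrightarrow L^2(0,1;H)\times V .
\]
By the implicit function theorem, $(y,u_0)\mapsto (S^1u_0)(\cdot+y)\in H^1(B)$ is analytic. Cauchy's estimates and Sobolev embedding give (C).

\subsection{Critical elements}
A \textbf{critical element} is a steady state or a non-stationary periodic orbit. Its \textbf{multipliers} are the nonzero eigenvalues of the derivative of $S^\tau$, or of a Poincar\'e map, respectively. It is \textbf{hyperbolic} if no multiplier has modulus one.

A hyperbolic critical element has a finite dimensional local unstable manifold $W^u$ and a finite codimensional local stable manifold $W^s$ \cite{Hen81}. These can be constructed by the implicit function theorem in spaces of sequences \cite{Irw70}. By (A) they are therefore analytic and depend analytically on $f$.

A \textbf{connection} from $\gamma_-$ to $\gamma_+$ is a solution on $\R$ which lies in $W^u(\gamma_-)$ for $t\ll0$ and in $W^s(\gamma_+)$ for $t\gg0$. It is \textbf{transverse} if, for $t_-\ll0\ll t_+$,
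\[
DS^{t_+-t_-}\big(T_{u(t_-)}W^u(\gamma_-)\big)+T_{u(t_+)}W^s(\gamma_+)=V .
\]

\subsection{Invariant jets}
Fix $m\ge0$ and $q\geq1$. Let $\A$ be the algebra of real polynomials in $z\in\R^m$ modulo terms of degree greater than $q$, and let $\Sigma$ be a diagonal $m\times m$ matrix with entries $\pm1$. A \textbf{parameter} is a triple $p=(r,\omega,N)\in(0,\infty)\times\A\times\A^m$ with
\[
\omega(0)>0,\qquad N(0)=0,\qquad \omega\circ\Sigma=\omega,\qquad N\circ\Sigma=\Sigma N.
\]
A \textbf{periodic jet} with parameter $p$ is a function $U:\R\to V\otimes\A$ such that $U(s+1,z)=U(s,\Sigma z)$ and
\begin{equation}\label{jet}
\omega\,\partial_sU+N\cdot\partial_zU-\Delta U+\dv(U\otimes U)=rf,
\end{equation}
with products taken in $\A$. It is \textbf{embedded} if $U(\cdot,0)$ has least period $1$ and $\partial_sU,\partial_{z_1}U,\dots,\partial_{z_m}U$ are linearly independent at every point $(s,0)$. A \textbf{steady jet} is defined in the same way, omitting $s$, $\omega$ and $\Sigma$.

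A jet is thus the Taylor expansion of an invariant manifold on which the dynamics is $\dot s=\omega(z)$, $\dot z=N(z)$. Indeed, along a solution of this system, $U(s(t),z(t))$ solves \eqref{NSr} up to $O(|z|^{q+1})$. Hence $U(s,\cdot)$ is the Taylor polynomial of the image under $S^1$ of a polynomial family of initial data. By (C), for polynomial $f$ all components of $U$ are analytic in $x\in\Omega$, with local bounds uniform in $s$. Equation \eqref{jet} is triangular with respect to the degree in $z$, so (B) also applies to it.

\subsection{Bifurcations}\label{sec:bif}
The five types of non-hyperbolic critical element in Theorem \ref{bif} are as follows. For a steady state, the imaginary spectrum of the linearized equation consists of a simple eigenvalue $0$ (fold) or a simple pair $\pm i\sigma$ (Hopf). For a periodic orbit, the multipliers of modulus one consist of a simple $1$ (fold), a simple $-1$ (period doubling), or a simple conjugate pair which are not roots of unity (Neimark--Sacker).

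In each case, solving \eqref{jet} degree by degree with the Fredholm alternative gives an embedded jet with the usual normal form \cite{Ioo88,Kuz04}:
\begin{center}
\small
\begin{tabular}{lccll}
type & $z$ & $q$ & $\omega$ & $N$\\ \hline
steady fold & $\R$ & 2 & & $bz^2$\\
Hopf & $\C$ & 3 & & $i\sigma z+(b+ib')z|z|^2$\\
periodic fold & $\R$ & 2 & $\omega_0+\omega_1z+\omega_2z^2$ & $bz^2$\\
period doubling & $\R$ & 3 & $\omega_0+\omega_2z^2$ & $bz^3$\\
Neimark--Sacker & $\C$ & 3 & $\omega_0+\omega_2|z|^2$ & $i\sigma z+(b+ib')z|z|^2$
\end{tabular}
\end{center}
Here $\Sigma=-1$ for period doubling, and $\Sigma=I$ otherwise. The bifurcation is \textbf{nondegenerate} if $b\ne0$ and $r$ unfolds it. For a fold, unfolding means that \eqref{jet} with $m=0$ has surjective linearization in $(U,p)$. For the other types it means that the critical eigenvalue or multiplier crosses the imaginary axis or unit circle with nonzero speed in $r$.

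\subsection{Thin sets}
Let $E$ be $C^\infty$ or $H^s$, $s\ge0$. At any point of its domain, a nonzero analytic function on a ball of $L^2$ has finite order of vanishing along some direction from a fixed countable dense subset of $E$. Its zero set therefore has empty interior in $E$. It is also a countable union of Borel sets, each of which meets all lines in some direction in countable sets. So a thin set meets $E$ in a meagre and shy set.

The next lemma replaces Sard's theorem.

\begin{lem}\label{section}
Let $\Psi$ be a real analytic map from an open subset of $L^2\times\R^l$ to $\R^{l'}$. Either the projection of $\Psi^{-1}(0)$ to $L^2$ is thin, or there are a nonempty open set $\OO\subset L^2$ and an analytic map $y:\OO\to\R^l$ with $\Psi(f,y(f))=0$.
\end{lem}

\begin{proof}
Replacing $\Psi$ by $|\Psi|^2$ and using separability, we may assume that $\Psi$ is scalar and that its domain is the product of a ball and a box. The case $l=0$ is immediate. For $l>0$ write $y=(y',t)$, and fix $t_0$ in the last interval of the box.

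Let $(f,y',t)$ be a zero of $\Psi$. If $\Psi(f,y',\cdot)\equiv0$, then $(f,y',t_0)$ is also a zero. Otherwise $t$ is a simple zero of some $\partial_t^j\Psi(f,y',\cdot)$. The simple zeros of $\partial^j_t\Psi$ lie on countably many analytic graphs $t=\eta(f,y')$. Apply the induction hypothesis to $\Psi(f,y',t_0)$ and to each $\Psi(f,y',\eta(f,y'))$.
\end{proof}

\section{Proof of the theorems}

\subsection{The transversality framework}
Write $v\odot w=v\otimes w+w\otimes v$. We use $\delta$ for the derivative with respect to $f$ in a direction $g\in L^2$.

\begin{defn}\label{family}
A \textbf{family} over a nonempty open set $\OO\subset L^2$ consists of data $(U_f,p_f,\Phi_f)$, $f\in\OO$, of one of two kinds.
\begin{enumerate}
\item Time runs over $\T=\R/2\mathbb Z$. The function $U_f$ is a jet with parameter $p_f$, and $\Phi_f\in L^2(\T;H\otimes\A^*)$. All data are analytic in $f$. A steady jet is regarded as constant in $s$, with $\omega=1$.
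\item Time runs over $\T=\R$. Here $\A=\R$, $p_f=(r,1,0)$ is constant, and $U_f$ solves \eqref{NSr}. The data $U_f(s)\in V$ and $\Phi_f(s)\in H$ are analytic in $f$, and for some $C,\eta>0$ and all $\|g\|_{L^2}\le1$,
\begin{equation}\label{bounds}
\begin{gathered}
\|U_f(s)\|_V\le C,\qquad \|\delta U_f(s)\|_V\le C(1+|s|),\\
\|\Phi_f(s)\|_H+\|\delta\Phi_f(s)\|_H\le Ce^{-\eta|s|}.
\end{gathered}
\end{equation}
\end{enumerate}
Put $\pair{\Phi}{w}=\int_\T\int_\Omega\Phi\cdot w\,dx\,ds$, using the duality of $\A^*$ and $\A$, and
\[
L_fw=\omega_f\,\partial_sw+N_f\cdot\partial_zw-\Delta w+\dv(U_f\odot w).
\]
In both cases we require $\Phi_f$ to solve the adjoint equation, that is,
\begin{equation}\label{adj}
\pair{\Phi_f}{L_fw}=0
\end{equation}
for every smooth divergence-free $w:\T\times\Omega\to\R^d\otimes\A$ which has compact support in $x$ and is bounded with all its derivatives.
\end{defn}

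A \textbf{cylinder polynomial} is a polynomial $c(u)$ in the values of $u$ at finitely many points of $\Omega$. For a jet, $c(U)$ is an $\A$-valued function of $s$. In Sections \ref{sec:osc} and \ref{sec:main} we prove:

\begin{lem}[Main Lemma]\label{main}
Suppose a family satisfies $\pair{\Phi_f}{g}=0$ for all $f\in\OO$ and $g\in L^2$. Then
\[
\pair{\Phi_f}{c(U_f)g}=0
\]
for all smooth $f\in\OO$, all $g\in L^2$ and all cylinder polynomials $c$.
\end{lem}

Its first consequence is a transversality theorem for jets of any order.

\begin{prop}\label{transv}
Fix a type of jet (steady or periodic, and $m,q,\Sigma$) and an analytic submanifold $\M$ of the space of parameters. For a generic force, the linearization of \eqref{jet} with respect to $U$ and $p\in\M$ is surjective at every embedded jet with parameter in $\M$. Its kernel then has dimension $\dim\M$.
\end{prop}

\begin{proof}
We treat periodic jets; for steady jets omit $s$. Write \eqref{jet} as $\mathcal E(f,U,p)=0$. Here $U$ lies in $H^1(\T;H\otimes\A)\cap L^2(\T;(V\cap H^2)\otimes\A)$ and $\mathcal E$ takes values in $L^2(\T;H\otimes\A)$. Both spaces are restricted by the symmetry $U(s+1,z)=U(s,\Sigma z)$.

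The map $\mathcal E$ is analytic. Its derivative in $U$ is triangular in the degree in $z$, and the diagonal blocks are compact perturbations of the invertible periodic Stokes operator. So $D_{(U,p)}\mathcal E$ is Fredholm of index $\dim\M$.

By parabolic regularity, embeddedness is an open condition on solutions. Near an embedded solution, the Lyapunov--Schmidt reduction replaces $\mathcal E=0$ by a finite system of analytic equations $\Psi(f,y)=0$ with $y\in\R^l$. Countably many such reductions cover all embedded solutions. Surjectivity fails exactly where there is a vector $\xi$ with
\begin{equation}\label{singular}
\Psi(f,y)=0,\qquad \xi\cdot\partial_y\Psi(f,y)=0,\qquad|\xi|^2=1 .
\end{equation}

Suppose that the forces for which \eqref{singular} is solvable do not form a thin set. By Lemma \ref{section} there is an analytic solution $(y(f),\xi(f))$ on an open set $\OO$. It gives embedded jets $(U_f,p_f)$ and nonzero functionals $\Phi_f$ annihilating the range of $D_{(U,p)}\mathcal E$, all analytic in $f$. Extend $\Phi_f$ to non-symmetric functions by symmetrization, which commutes with $L_f$. We obtain a family of the first kind. Differentiating $\mathcal E(f,U_f,p_f)=0$ gives $\pair{\Phi_f}{g}=0$, so Lemma \ref{main} applies.

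Fix a smooth $f\in\OO$. By compactness, there is a map $e$, given by evaluation at finitely many points of $\Omega$, with two properties: it keeps $\partial_sU,\partial_{z_1}U,\dots,\partial_{z_m}U$ independent along $z=0$, and it is injective on the orbit. Then $e\circ U$ embeds a neighbourhood of $\{z=0\}$ in the quotient of $\R\times\R^m$ by $(s+1,z)\sim(s,\Sigma z)$. Every smooth function $\psi$ on this quotient therefore equals $c\circ e\circ U$ near $z=0$, for some smooth $c$. Approximating $c$ by polynomials in $C^q$ gives $\pair{\Phi_f}{\psi g}=0$ for all $g\in H$. The fields $\psi g$ span a dense subspace of the target of $\mathcal E$. Hence $\Phi_f=0$, a contradiction.
\end{proof}

We apply the proposition to countably many manifolds $\M$, always in the same way. Consider changes of the variables $(s,z)$ which take a given jet to jets with parameter in $\M$. Their infinitesimal generators give kernel vectors, and independent generators give independent vectors because the jet is embedded. So for a generic force,
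\begin{equation}\label{count}
\text{such changes of variables depend on at most $\dim\M$ real constants.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{KS} using Lemma \ref{main}]
Take a periodic orbit and a finite set of its multipliers, closed under conjugation. Let $m$ be the total algebraic multiplicity of this set, and $m_0$ the multiplicity of $1$ in it. Floquet's theorem gives an embedded jet with $q=1$ and the following form. The matrix $\Sigma$ is $-1$ on the coordinates of the negative multipliers and $1$ on the others. The matrix $N$ is in real Jordan form and commutes with $\Sigma$. Finally $\omega=\omega_0+\omega_1\cdot z$, where $\omega_1$ involves only the $m_0$ coordinates of the multiplier $1$.

Define $\M$ by keeping the Jordan structure of $N$, letting its eigenvalues vary in a family with $j$ real parameters, and leaving $\omega_0$ and $\omega_1$ free. Put $\iota=0$ if $r$ is fixed and $\iota=1$ if $r$ is free. Then $\dim\M=j+1+m_0+\iota$. Consider the substitutions
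\[
(s,z)\mapsto(s+\beta_0+\beta_1\cdot z,\ Cz),
\]
where $\beta_1$ involves the same $m_0$ coordinates, and $C$ is invertible and commutes with $N$ and $\Sigma$. They keep the parameter in $\M$. The centralizer of a matrix has dimension at least its size, so they depend on at least $1+m_0+m$ constants. By \eqref{count},
\begin{equation}\label{linear}
m\le j+\iota .
\end{equation}
Omitting $s$, $\omega$ and $\beta$ gives the same inequality for a steady state. There $N$ is the linearized equation restricted to a sum of generalized eigenspaces.

\smallskip
(1) Here $\iota=0$. Take all multipliers of modulus one, and let only the imaginary parts of the nonreal eigenvalues of $N$ vary. Then $j$ is the number of distinct conjugate pairs of these eigenvalues, so $2j\le m\le j$. Hence $m=0$.

Next take one real multiplier, or one conjugate pair. We may take $j=1$ or $j=2$ respectively. (For a steady state, eigenvalues with the same multiplier differ by integer multiples of $2\pi i/\tau$, and we keep these differences fixed.) By \eqref{linear} the multiplier is simple. Only countably many manifolds $\M$ have been used.

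\smallskip
(3) Take $m=0$, and let $\M$ be a single point with $1/\omega\in\tau\mathbb Q$. The time shifts contradict \eqref{count}, so no periodic orbit has period in $\tau\mathbb Q$.

\smallskip
(2) By separability, countably many analytic families of hyperbolic critical elements account for all of them. Their local invariant manifolds are covered by countably many analytic charts. Thus every connection corresponds to a zero of one of countably many maps
\[
\Psi(f,y)=h\big(f,S^{T}v(f,y)\big),\qquad T\in\mathbb N,
\]
where $v(f,\cdot)$ parametrizes a piece of $W^u(\gamma_-)$ and the submersion $h(f,\cdot)$ defines a piece of $W^s(\gamma_+)$. Failure of transversality is expressed by \eqref{singular}. If it occurs for a set of forces that is not thin, Lemma \ref{section} gives an analytic solution $(y(f),\xi(f))$ on an open set $\OO$. Let $U_f$ be the corresponding connection, with $U_f(0)=v(f,y(f))$.

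The nonzero covector $\xi\cdot D_uh$ at $U_f(T)$ annihilates $TW^s(\gamma_+)$ and the image of $TW^u(\gamma_-)$. Pull it back by the linearized flow to define $\Phi_f(s)$ for $s\le T$. The linearized flow contracts $V/TW^u$ near $\gamma_-$, so $\Phi_f$ decays exponentially as $s\to-\infty$. Near $\gamma_+$ the linearized flow is invertible and expanding on $V/TW^s$. So $\Phi_f$ extends to $s\ge T$ as an exponentially decaying solution of the adjoint equation.

Consider the successive returns to Poincar\'e sections of $\gamma_\pm$, or integer times in the case of steady states. At these times the orbit is given by the implicit function theorem in a space of bounded sequences. Likewise the covectors are given by it in a space of exponentially decaying sequences. Both are therefore analytic in $f$ with values in these spaces. The $j$-th return time has derivative $O(|j|)$ in $f$. After shrinking $\OO$ we obtain \eqref{bounds}, and hence a family of the second kind. Moreover,
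\[
r\pair{\Phi_f}{g}=\int_\R\frac{d}{ds}\langle\Phi_f(s),\delta U_f(s)\rangle\,ds=0 .
\]

Fix a smooth $f\in\OO$ and $g\in L^2$. The closure of the orbit $U_f$ is compact in $C(\overline\Omega;\R^d)$. By Lemma \ref{main} and the Stone--Weierstrass theorem, the image under $U_f$ of the finite signed measure $\langle\Phi_f(s),g\rangle\,ds$ is zero. The map $s\mapsto U_f(s)$ is injective: otherwise, by (A), the connection would be a hyperbolic critical element, along which transversality holds. Hence the measure itself is zero for every $g$, and $\Phi_f=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bif}]
Now $r$ is free. Apply \eqref{linear} to the multipliers of modulus one, as in (1) above. We get $2j\le m\le j+1$. So a non-hyperbolic critical element has $(m,j)=(1,0)$ or $(2,1)$. A periodic orbit whose critical multipliers are a prescribed pair of nonreal roots of unity would allow $m=2$ and $j=0$, since $\omega_0$ then determines $N$. This is excluded too. Only the five types of Section \ref{sec:bif} remain.

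Suppose that $b=0$. Let $\M$ consist of the normal forms of the given type with $b=0$, with $r$ and all other coefficients free. The following substitutions preserve $\M$. The $\beta_i$ are real, and the $\alpha_i$ are complex when $z$ is.
\begin{center}
\small
\begin{tabular}{lcllc}
type & $\dim\M$ & added to $s$ & new $z$ & constants\\ \hline
steady fold & 1 & & $\alpha_1z+\alpha_2z^2$ & 2\\
Hopf & 3 & & $\alpha_1z+\alpha_3z|z|^2$ & 4\\
periodic fold & 4 & $\beta_0+\beta_1z+\beta_2z^2$ & $\alpha_1z+\alpha_2z^2$ & 5\\
period doubling & 3 & $\beta_0+\beta_2z^2$ & $\alpha_1z+\alpha_3z^3$ & 4\\
Neimark--Sacker & 5 & $\beta_0+\beta_2|z|^2$ & $\alpha_1z+\alpha_3z|z|^2$ & 6
\end{tabular}
\end{center}
Each row contradicts \eqref{count}. Hence $b\neq0$.

For the folds, the unfolding condition is Proposition \ref{transv} with $m=0$ and all parameters free. For the other three types take $q=1$, and let $\M$ consist of the critical linear normal forms, with $r$ free. Its dimension is $2$ for Hopf, $2$ for period doubling and $3$ for Neimark--Sacker. This equals the number of real constants in $\alpha_1$ and, in the periodic cases, $\beta_0$. So the kernel consists entirely of infinitesimal changes of variables, and these do not change $r$. The critical element and its simple critical eigenvalue continue analytically in $r$. If the crossing speed were zero, the derivative of this continuation would be a kernel vector which does change $r$. This is impossible.
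\end{proof}

\begin{proof}[Proof of Corollary \ref{takens}]
The set $X$ is finite dimensional by \cite{MP76}, and $S^\tau$ is injective on it by (A). By Theorem \ref{KS} the periodic points of $S^\tau$ in $X$ are hyperbolic steady states, so there are finitely many of them. Apply the theorem quoted in the introduction.
\end{proof}

\subsection{Oscillating solutions}\label{sec:osc}
Fix a family. For a smooth $f\in\OO$ write $u=U_f$, $\Phi=\Phi_f$ and $L=L_f$. We complexify all spaces and extend all pairings bilinearly. For a vector $k$ put $u_k=k\cdot u$ and $\partial_k=k\cdot\nabla$. Throughout, $n,a\in\R^d$ are orthonormal and $P=I-n\otimes n$.

Let $F=\sum_j\kappa^{2-j}F_j(s,x)$ be a formal series, with $j$ bounded below. We look for formal series $W=\sum\kappa^{-j}W_j$ and $\pi=\sum\kappa^{1-j}\pi_j$ with
\begin{equation}\label{wkb}
L(e^{\kappa n\cdot x}W)+\nabla(e^{\kappa n\cdot x}\pi)=e^{\kappa n\cdot x}F,\qquad \dv(e^{\kappa n\cdot x}W)=0 .
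\end{equation}
Put $L'W=\omega\partial_sW+N\cdot\partial_zW-\Delta W+u\cdot\nabla W+W\cdot\nabla u$. Then \eqref{wkb} reads
\begin{equation}\label{rec}
\begin{aligned}
W_j-\pi_jn&=(u_n-2\partial_n)W_{j-1}+L'W_{j-2}+\nabla\pi_{j-1}-F_j,\\
n\cdot W_j&=-\dv W_{j-1}.
\end{aligned}
\end{equation}
This recursion has a unique solution, and we call $W$ the \textbf{response} to $F$. If $F_j$ is the first nonzero coefficient of $F$, then the series $W$ starts with $W_j=-PF_j$.

Suppose that the $F_j$ are supported in a fixed compact subset of $\Omega$ and are bounded with all derivatives, and that $\kappa=\pm i\lambda$ with $\lambda\to\infty$. Then the response can be truncated to an exactly divergence-free field. Indeed, with $\nabla^\kappa=\kappa n+\nabla$, the operator $\nabla^\kappa\cdot\nabla^\kappa$ is invertible on formal series, and
\[
W_i=\sum_l\nabla^\kappa_l\Gamma_{il},\qquad \Gamma_{il}=(\nabla^\kappa\cdot\nabla^\kappa)^{-1}(\nabla^\kappa_lW_i-\nabla^\kappa_iW_l).
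\]
Truncate the antisymmetric series $\Gamma$ and take $\dv(e^{\kappa n\cdot x}\Gamma)$. For any given $J$, a sufficiently long truncation solves the first equation in \eqref{wkb} up to $O(\lambda^{-J})$ in $C^J$.

Let $W[\psi]$ be the response to $F=-\kappa^2\psi a$, where $\psi(s,x)$ is a scalar. From \eqref{rec} we get $\pi_0=0$, $\pi_1=-\partial_a\psi$ and
\begin{equation}\label{W}
\begin{aligned}
W_0&=\psi a,\qquad W_1=(u_n\psi-2\partial_n\psi)a-(\partial_a\psi)n,\\
W_2&=\big((u_n-2\partial_n)^2\psi\big)a+PL'(\psi a)-P\nabla\partial_a\psi\\
&\qquad+\big(3\partial_n\partial_a\psi-\partial_a(u_n\psi)\big)n .
\end{aligned}
\end{equation}
Let $A=\sum\mu^{-j}A_j$ denote $W[1]$ with $\kappa=\mu$. Then
\begin{equation}\label{A}
A_0=a,\qquad A_1=u_na,\qquad n\cdot A_2=-\partial_au_n .
\end{equation}

Let $Y\subset\Omega$ be finite. A \textbf{feedback} over $Y$ is an expression which is polynomial in $u(x)$, its spatial derivatives at $x$, and the values $u(y)$ for $y\in Y$, with coefficients smooth in $x$. A vector-valued expression $F$ with compact support in $\Omega$ is \textbf{null} if
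\[
\pair{\Phi_f}{F(U_f)}=0\quad\text{for every smooth } f\in\OO .
\]
A symmetric matrix-valued expression $Q$ is called null if $\dv Q$ is null. Scalar multiples of $I$ are null, since $\Phi_f$ is divergence-free.

The next lemma produces new null expressions from old ones.

\begin{lem}\label{osc}
Let $G\subset\Omega\setminus Y$ be open. Let $F_\chi$ be a feedback over $Y$ which depends on $\chi\in C_c^\infty(G)$ through a linear differential operator, and which is null for every $\chi$. Fix $\chi$ and define a polynomial $F(\mu)$ in $\mu$ by
\[
F_{\chi e^{-\mu n\cdot x}}=e^{-\mu n\cdot x}F(\mu).
\]
Let $B$ be the response to $F(\mu)$ with $\kappa=-\mu$. Then every coefficient of the formal series
\[
F^\sharp=e^{-\mu n\cdot x}D_uF(\mu)\big[e^{\mu n\cdot x}A\big]-\dv(A\odot B)
\]
is null. Here the derivative $D_u$ is taken with the values on $Y$ held fixed.
\end{lem}

\begin{proof}
Fix a smooth $f\in\OO$, put $\mu=i\lambda$, and write $F=F_{\chi e^{-\mu n\cdot x}}$. Choose $\theta\in C^\infty_c(G)$ equal to $1$ near the support of $\chi$. We differentiate in the direction
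\[
g=-r^{-1}\mu^2\theta\,e^{\mu n\cdot x}a,\qquad \|g\|_{L^2}=O(\lambda^2).
\]
Let $v$ and $w$ be divergence-free truncations of $e^{\mu n\cdot x}W[\theta]$ and $e^{-\mu n\cdot x}B$. Up to gradients and errors $O(\lambda^{-J})$ in $C^J$, they satisfy $Lv=rg$ and $Lw=F$.

Differentiating \eqref{jet} gives
\[
L\,\delta U=rg+(\delta r)f-(\delta\omega)\partial_su-\delta N\cdot\partial_zu .
\]
The last three terms are $O(\lambda^2)$ with all their derivatives. The difference $\rho=\delta U-v$ is $O(\lambda^2(1+|s|))$ in $L^2$ on unit time intervals. By (B), for any $l$ and all sufficiently large $J$, the derivatives of $\rho$ up to order $l$ are also $O(\lambda^2(1+|s|))$.

Now differentiate the identities $\pair{\Phi_f}{F(U_f)}=0$ and \eqref{adj}, keeping $\lambda$ and $w$ fixed. This is justified by (B) and \eqref{bounds}. We get
\begin{align*}
0&=\pair{\delta\Phi}{F}+\pair{\Phi}{DF[\delta U]},\\
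0&=\pair{\delta\Phi}{Lw}+\pair{\Phi}{\dv(\delta U\odot w)+(\delta\omega)\partial_sw+\delta N\cdot\partial_zw}.
\end{align*}
The field $\delta\Phi$ is divergence-free and of size $O(\lambda^2)$. Subtracting gives
\[
\pair{\Phi}{DF[\delta U]-\dv(\delta U\odot w)-(\delta\omega)\partial_sw-\delta N\cdot\partial_zw}=O(\lambda^{2-J}).
\]

Substitute $\delta U=v+\rho$. Each term containing $\rho$, $\delta\omega$ or $\delta N$ is the integral of $e^{-i\lambda n\cdot x}$ against a function compactly supported in $x$. The $x$-derivatives of this function up to order $l-C$ are $O(\lambda^C)$ in $L^1(\T\times\Omega)$, where $C$ does not depend on $l$ or $J$. Integrating by parts, these terms are $O(\lambda^{2C-l})$.

Since $v$ vanishes near $Y$, the remaining terms form a truncation of the series $\pair{\Phi}{F^\sharp}$. As $l$ and $J$ can be taken arbitrarily large, this series is an asymptotic expansion of zero. So all its coefficients vanish.
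\end{proof}

If $F_\chi=\dv Q_\chi$ with $Q_\chi$ symmetric, then $F^\sharp=\dv Q^\sharp$, where
\begin{equation}\label{Qsharp}
Q^\sharp=e^{-\mu n\cdot x}D_uQ(\mu)\big[e^{\mu n\cdot x}A\big]-A\odot B,
\end{equation}
$Q(\mu)$ is defined like $F(\mu)$, and $B$ is the response to $-\mu Q(\mu)n+\dv Q(\mu)$.

We shall often need only the terms of highest degree in $(n,a)$. Call $k\in\C^d\setminus\{0\}$ \textbf{isotropic} if $k\cdot k=0$. The isotropic vectors span $\C^d$, and the matrices $k\otimes k$ span the traceless symmetric matrices. Since $d\le3$, two isotropic vectors are orthogonal only if they are proportional.

\begin{lem}\label{top}
Let $Q(n,a)$ be a polynomial of degree at most $j$ in $(n,a)$, homogeneous in $a$, which is null for all orthonormal $n,a$. Then its part of degree $j$, evaluated at $n=a=k$, is null for every isotropic $k$.
\end{lem}

\begin{proof}
After scaling, $k=e_1-ie_2$ with $e_1,e_2$ orthonormal. Substitute $n=\operatorname{Re}(e^{i\vartheta}k)$ and $a=\operatorname{Re}(ie^{i\vartheta}k)$, and take the Fourier coefficient of $e^{ij\vartheta}$.
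\end{proof}

The coefficients $W_0,W_1,W_2$ in \eqref{W} have degrees $1,2,3$ in $(n,a)$. The term $PL'(\psi a)$ contributes $-\psi(\partial_au_n)n$ in degree $3$. At $n=a=k$ their parts of top degree are
\begin{equation}\label{Wtop}
\psi k,\quad(\psi u_k-3\partial_k\psi)k,\quad
\big(\psi u_k^2-4\psi\,\partial_ku_k-5u_k\partial_k\psi+8\partial_k^2\psi\big)k .
\end{equation}

\subsection{Proof of the main lemma}\label{sec:main}
Let $c$ be a cylinder polynomial, depending on the values on a finite set $Y$. Suppose that $\pair{\Phi_f}{c(U_f)g}=0$ for all $g$ and all smooth $f\in\OO$. This holds for $c=1$ by hypothesis. By induction on the degree, it suffices to prove the same statement for $c(u)u_i(x')$, for every $x'\in\Omega$ and every coordinate $i$. Note that $c=c(u)$ does not depend on $x$. In Steps 1, 2 and 4, $\chi$ ranges over $C_c^\infty(\Omega\setminus Y)$.

\medskip
\emph{Step 1. For isotropic $k$, the feedback}
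\begin{equation}\label{Q0}
Q_\chi=c\,\big(\chi u_k^2-8\chi\,\partial_ku_k-2u_k\partial_k\chi\big)\,k\otimes k
\end{equation}
\emph{is null.}

Apply Lemma \ref{osc} to $F_\chi=c\chi a$. Here $D_uF=0$ and $B=-\mu^{-2}W[c\chi]$, with $\kappa=-\mu$. The coefficient of $\mu^{-4}$ shows that
\[
A_2\odot W_0-A_1\odot W_1+A_0\odot W_2
\]
is null. By Lemma \ref{top} with $j=4$ and by \eqref{Wtop}, so is $c\,k\otimes k$ multiplied by
\[
\chi(u_k^2-4\partial_ku_k)-u_k(\chi u_k-3\partial_k\chi)
+\chi u_k^2-4\chi\,\partial_ku_k-5u_k\partial_k\chi+8\partial_k^2\chi .
\]
The term containing $\partial_k^2\chi$ is null by the assumption on $c$. The remaining terms give \eqref{Q0}.

\medskip
\emph{Step 2. For isotropic $k$, the feedback $\chi c\,u_k\,\bar k\otimes\bar k$ is null.}

Apply \eqref{Qsharp} to \eqref{Q0}. We have $Q(\mu)=Q_\chi+2\mu(n\cdot k)\chi c\,u_k\,k\otimes k$, and therefore
\[
B=2(n\cdot k)^2\chi c\,u_k\,Pk+O(\mu^{-1}).
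\]
Consider the coefficient of $\mu^0$ in $Q^\sharp$. The contribution of the first term of \eqref{Qsharp} involves only $A_0$, $A_1$ and at most one further factor $n$. So it has degree at most $3$ in $(n,a)$. The second term contributes
\[
-2(n\cdot k)^2\chi c\,u_k\ a\odot\big(k-(n\cdot k)n\big).
\]
The part of degree $5$ is thus $2(n\cdot k)^3\chi c\,u_k\,a\odot n$. Apply Lemma \ref{top} with the isotropic vector $\bar k$, and note that $\bar k\cdot k\ne0$.

\medskip
\emph{Step 3. Let $\zeta$ be a scalar feedback over a finite set $Y'$ which contains no derivatives of $u$. Let $M_0(x)$ be a smooth symmetric matrix on an open set $G\subset\Omega\setminus Y'$, nowhere a multiple of $I$. If $\chi\zeta M_0$ is null for all $\chi\in C^\infty_c(G)$, then so is $\chi\zeta M$ for every symmetric matrix $M$.}

For $Q=\chi\zeta M_0$ we have $B=\mu^{-1}PQn+O(\mu^{-2})$. The coefficient of $\mu^{-1}$ in $Q^\sharp$ is
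\[
D_uQ[u_na]-a\odot\big(Qn-(n\cdot Qn)n\big).
\]
By Lemma \ref{top} with $j=4$, the feedback $\chi\zeta\,(k\cdot M_0k)\,k\otimes k$ is null for every isotropic $k$. Near any point of $G$ we can choose $k$ with $k\cdot M_0k\ne0$, and absorb this factor into $\chi$. So $\chi\zeta\,k\otimes k$ is null for $\chi$ supported near that point. Repeating the argument with $M_0=k\otimes k$ gives $\chi\zeta\,k'\otimes k'$ for every other isotropic direction $k'$. These matrices, together with $k\otimes k$ and $I$, span all symmetric matrices. A partition of unity completes the step.

\medskip
\emph{Step 4. For orthonormal $n,a$ and every $j\ge0$, the feedback $\chi c\,(\partial_a^ju_n)\,a\otimes a$ is null.}

For $j=0$ this follows from Steps 2 and 3, since the isotropic vectors span $\C^d$. Assume it for $j$, put $\zeta=c\,\partial_a^ju_n$, and apply \eqref{Qsharp} to $Q=\chi\zeta\,a\otimes a$. Since $Qn=0$,
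\[
B=-\mu^{-2}\partial_a(\chi\zeta)\,a+O(\mu^{-3}).
\]
The operator $\partial_a$ commutes with multiplication by $e^{\mu n\cdot x}$. So by \eqref{A} the first term of \eqref{Qsharp} is
\[
\chi c\,\partial_a^j(n\cdot A)\,a\otimes a=-\mu^{-2}\chi(\partial_a\zeta)\,a\otimes a+O(\mu^{-3}).
\]
The coefficient of $\mu^{-2}$ in $Q^\sharp$ is therefore $(\chi\,\partial_a\zeta+2\zeta\,\partial_a\chi)\,a\otimes a$. Its second summand is null by the induction hypothesis. Hence so is the first.

\medskip
\emph{Step 5. Separating the two points.}

Let $\nabla^{\rm sym}$ denote the symmetric gradient. For $x,x'\in\Omega$ and a real symmetric matrix $M$, define the vector
\[
Z_M(x,x')=\int_\T\big\langle M:\nabla^{\rm sym}\Phi(s,x),\ c(u(s))\,u(s,x')\big\rangle\,ds\ \in\R^d,
\]
where the bracket is the duality of $\A^*$ and $\A$. It is smooth, divergence-free in $x'$, and continuous in $f\in\OO\cap C^\infty$. For polynomial $f$ it is analytic in $x'\in\Omega$ by (C). For a family of the second kind we use here that the orbit is relatively compact in $V$, so that the analyticity bounds are uniform in $s$.

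By Step 4 and continuity in $x$, all derivatives of the function
\[
t\mapsto n\cdot Z_{a\otimes a}(x,x+ta)
\]
vanish at $t=0$. For polynomial $f$ this function therefore vanishes for $|t|<\dist(x,\partial\Omega)$. By density the same holds for every smooth $f\in\OO$. (On the torus, read the injectivity radius in place of $\dist(x,\partial\Omega)$.) Writing $y=x'-x$, we conclude that
\begin{equation}\label{wedge}
(Ky)\cdot Z_{y\otimes y}(x,x')=0\qquad\text{for } |y|<\dist(x,\partial\Omega)
\end{equation}
and for every antisymmetric matrix $K$.

Fix $x'$ and put $Y'=Y\cup\{x'\}$. Let $G$ be the ball about $x'$ of radius $\frac12\dist(x',\partial\Omega)$, with $Y'$ removed. Identity \eqref{wedge} says that $\chi\zeta M_0$ is null for all $\chi\in C_c^\infty(G)$, where
\[
\zeta=c\,(Ky)\cdot u(x'),\qquad M_0=y\otimes y .
\]
By Step 3 we may replace $M_0$ by any symmetric $M$. Hence $(Ky)\cdot Z_M(x,x')=0$ for all $K$ and $M$ and all $x\in G$. By continuity this holds on the whole ball.

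Now fix $x$ and $M$, and let $f$ be polynomial. We have shown that the field $x'\mapsto Z_M(x,x')$ is parallel to $y=x'-x$ near $x$. A divergence-free field with this property has the form $C(y/|y|)\,|y|^{-d}y$. Our field is bounded, so it vanishes near $x$. Being analytic, it vanishes for all $x'\in\Omega$. By density, $Z_M\equiv0$ for every smooth $f\in\OO$ and every $M$.

Thus, for each $x'$ and $i$, the field
\[
x\mapsto\int_\T\big\langle\Phi(s,x),\ c(u(s))\,u_i(s,x')\big\rangle\,ds
\]
has zero symmetric gradient. It belongs to $V$, so it is zero by Korn's identity. In other words, $\pair{\Phi}{c(u)u_i(x')g}=0$ for all $g$. This completes the induction and the proof of Lemma \ref{main}.\qed

\end{document}
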